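\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The $p$-adic Riemann hypothesis in fixed weight]{The $p$-adic Riemann hypothesis for overconvergent modular forms of fixed weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1998 D. Wan conjectured that the slopes of the operator $U_p$ on overconvergent modular forms of a given level have bounded denominators. He described this as a $p$-adic Riemann hypothesis for Dwork's unit root $L$-functions of the universal elliptic curve, and pointed out that it was open even for a single weight. In this article we solve the problem for each fixed integer weight $k$, for every prime $p\geq 5$ and every level prime to $p$, with no hypothesis on residual Galois representations. We show that every interval of length one contains $O(1+|k|)$ slopes, a bound of the optimal order in $k$. Consequently all of the eigenvalues of $U_p$ in weight $k$ lie in one finite extension of $\Q_p$. We also determine, with an error bounded independently of the weight, the number of slopes below each term of an explicit sequence of integers. Wan's further prediction that the bound on the denominators is independent of $k$ is not proved here.
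\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and context}

Let $p$ be a prime, let $N$ be a positive integer prime to $p$, and let $v$ denote the $p$-adic valuation with $v(p)=1$. For each $k\in\Z$ the Hecke operator $U_p$ acts compactly on overconvergent modular forms of weight $k$ and tame level $\Gamma_1(N)$, and its Fredholm determinant $D(k,T)$ is an entire function with coefficients in $\Z_p$ (see \cite{Co97,Ka73}). The valuations of the reciprocal zeros of $D(k,T)$, counted with multiplicity, are called the \emph{slopes} of weight $k$. These zeros also have a geometric meaning. For $N\geq5$, if $x$ is an ordinary closed point of $Y_1(N)$ over $\mathbb{F}_p$, let $\alpha(x)$ be the unit root of the corresponding elliptic curve. The \emph{unit root $L$-function}
\[L(k,T):=\prod_x\left(1-\alpha(x)^kT^{\deg x}\right)^{-1}\]
studied by B. Dwork is then equal to $D(k+2,T)/D(k,pT)$ apart from the Euler factors at the cusps, whose zeros are roots of unity \cite{Dw71,Ka73}.

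Slopes play for $L(k,T)$ the part which the real parts of zeros play for a complex $L$-function. D. Wan conjectured in \cite{Wa98} that they have bounded denominators, uniformly in $k$, and in \cite[Conjecture 2.8]{Wa99} he presented this statement as a $p$-adic Riemann hypothesis. He observed there that no nontrivial case was known even for fixed $k$, and asked the stronger question of whether the multiplicities of the slopes are bounded \cite[Question 2.10]{Wa99}. As evidence he showed that the number of slopes in $[0,A]$ is $O(A)$ for $A\geq1$. This bounds the multiplicities on average, but bounds the multiplicity of an individual slope only by a linear function of that slope.

In a few situations where the modular curve has genus zero the slopes can be computed outright. The model result of this kind is due to K. Buzzard and F. Calegari \cite{BuCa05}:
\begin{theorem}\label{th:bc}
If $p=2$, $N=1$ and $k=0$ then the slopes of the overconvergent cusp forms are the integers $1+2v((3j)!/j!)$ for $j\geq 1$.
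\end{theorem}

The \emph{ghost conjecture} of J. Bergdall and R. Pollack \cite{BePo19} proposes a far-reaching extension of this formula, subject to a regularity condition. R. Liu, N. X. Truong, L. Xiao and B. Zhao \cite{LTXZ} proved it for $p\geq 11$ for those forms whose residual Galois representation is absolutely irreducible and has reducible and very generic restriction to the decomposition group at $p$. The slopes of such forms are in particular half-integers. Further cases have recently been treated in \cite{BePo26,Wang26}. In another direction, slopes near the boundary of weight space were described for definite quaternion algebras by Liu, Wan and Xiao \cite{LWX17}, but that region contains none of the weights considered here. For general $p$ and $N$ there are also forms whose residual representation is irreducible at $p$. Their slopes appear to depend on global data, and as is remarked in the introduction of \cite{LTXZ} it is difficult even to formulate a ghost conjecture for them. In this article we treat all forms of a given weight at once. We will not compute the slopes, but will instead separate them into groups of bounded size.

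\subsection{A sequence of integers}\label{ss:defs}

The points of separation are given by an explicit formula. Fix $p\geq5$ and $k\in\Z$.
\begin{definition}\label{de:adm}
Let $L_0:=\max\{|k-1|,16\}$ and let $e$ be the least integer such that $p^{e-1}\geq 2L_0$. A positive integer $M$ is \emph{admissible} if $M\equiv p^e \pmod{(p-1)p^e}$.
\end{definition}
The admissible integers form an arithmetic progression whose first term and common difference are $O(1+|k|)$. Given an admissible $M$ we always write $n:=M/p$. Call an integer $q\geq0$ \emph{classical} if $q\equiv k-2\pmod{p-1}$, and define
\begin{align*}
Q^+&:=\{q\text{ classical}\colon 2M<q+1\leq (p+1)M\},\\
Q^-&:=\{q\text{ classical}\colon (p+1)n<q+1\leq 2M\}
\end{align*}
and $Q:=Q^+\cup Q^-$. The sets $Q^+$ and $Q^-$ have $M$ and $n$ elements respectively, and neither contains $k-2$. We may therefore define a rational function $\gamma$ and an integer $\sigma(M)$ by
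\[\gamma(s):=p^{-n}\,\frac{\prod_{q\in Q^+}(s-q)}{\prod_{q\in Q^-}(s-q)},\qquad \sigma(M):=M+v(\gamma(k-2)).\]

\subsection{The main theorem}

Our result is the following:
\begin{theorem}\label{th:main}
Let $p\geq5$ be prime and let $N\geq1$ be prime to $p$. There exists $C>0$, depending only on $p$ and $N$, such that the following hold for every $k\in\Z$.
\begin{enumerate}[(i)]
\item Every interval of length one contains at most $C(1+|k|)$ slopes of weight $k$, counted with multiplicity. In particular every slope of weight $k$ has denominator at most $C(1+|k|)$.
\item There is a finite extension of $\Q_p$ which contains all of the zeros of $D(k,T)$, and all of the Hecke eigenvalues of all overconvergent eigenforms of weight $k$, tame level $\Gamma_1(N)$ and finite slope.
\item If $N\geq4$ and $M$ is admissible, then the number of slopes of weight $k$ which are less than $\sigma(M)$, and the number which are at most $\sigma(M)$, both differ from
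\[\frac{p+1}{24}\,[SL_2(\Z):\Gamma_1(N)]\cdot M\]
by at most $C$.
\end{enumerate}
\end{theorem}
It follows from (ii) that for each $k$ the zeros and poles of $L(k,T)$ lie in a finite extension of $\Q_p$. The multiplicity bound in (i) has the correct order of growth, since the classical forms which are new at $p$ all have slope $(k-2)/2$ and their number grows linearly with $k$ (for $k$ even if $N\leq 2$). Thus Wan's question on multiplicities has a positive answer in each weight, although not uniformly in the weight. Theorem \ref{th:main} does not give a bound on the denominators which is uniform in $k$, and we return to this point in \S\ref{se:uniform}.

\section{Outline of the method and statement of the technical theorem}\label{se:outline}

As in \cite{Bu04,LTXZ,LWX17} we will model $U_p$ by a matrix of weighted composition operators on a space of $p$-adic analytic functions. The integer $k$ is fixed from now on. Let $\omega$ be the Teichm\"uller character, and for $|s|\leq1$ and $d\in\Z_p^\times$ put $\chi_s(d):=\omega(d)^{k-2}\exp(s\log(d/\omega(d)))$. If $g=\sm abcd\in GL_2(\Z_p)$ with $d$ a unit, and $f$ is a polynomial, define a power series by
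\begin{equation}\label{eq:action}(f|g)(z):=\chi_s(d)\left(1+\frac{cz}{d}\right)^sf\left(\frac{az+b}{cz+d}\right).\end{equation}
When $s=q$ is classical this agrees on the space $\PP_q$ of polynomials of degree at most $q$ with the usual right action $(cz+d)^qf((az+b)/(cz+d))$, which we use for arbitrary invertible matrices. Let $I\subset GL_2(\Z_p)$ be the Iwahori subgroup defined by $p\mid c$. For $s\in\Z_p$ the formula $g\cdot f:=f|g^{-1}$ is a left action of $I$ on the Tate algebra $\Q_p\langle z\rangle$, so every $t\times t$ matrix $\Theta$ over the group ring $\Z_p[I]$ defines an operator $\Theta(s)$ on $\Q_p\langle z\rangle^t$.

Fix representatives $g_0,\ldots,g_p$ for $I\backslash GL_2(\Z_p)$. For $x\neq y$ the matrix $g_{xy}:=g_yg_x^{-1}\sm0110$ has a unit as its lower right entry, and for a tuple of polynomials $\ba=(\ba_0,\ldots,\ba_p)$ we define
\[(B(s)\ba)_x:=\sum_{y\neq x}\ba_y|g_{xy}.\]
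We identify operators with their matrices in the basis of monomials, so that each row and column is labelled by a component together with a \emph{degree} $m\geq0$. Let $D$ be the substitution $z\mapsto pz$, which is multiplication by $p^m$ in degree $m$.

Given $h\geq1$, $t:=h(p+1)$ and $\Theta\in GL_t(\Z_p[I])$, define
\begin{equation}\label{eq:U}U(s):=\Theta(s)\,D\,B(s)^{\oplus h}\qquad(s\in\Z_p).\end{equation}
For $s\in\Z_p$ it is immediate from \eqref{eq:action} that $B(s)$ has entries in $\Z_p$ and that the entries of $\Theta(s)$ with row degree $m$ and column degree $m'$ satisfy
\begin{equation}\label{eq:theta}v(\Theta(s)_{m,m'})\geq\max\{0,m-m'\}.\end{equation}
The rows of $U(s)$ of degree $m$ are therefore divisible by $p^m$. Hence $U(s)$ is compact and has a Fredholm determinant in the sense of \cite{Se62}, and we may speak of its slopes. Most of our work goes into the following:
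\begin{theorem}\label{th:tech}
Let $p\geq5$, let $U(s)$ be as in \eqref{eq:U} and let $M$ be admissible. If $\mathcal{N}_<$ and $\mathcal{N}_\leq$ denote the number of slopes of $U(k-2)$ which are respectively less than $\sigma(M)$ and at most $\sigma(M)$, then
\[t(M-1)\leq\mathcal{N}_<\leq tM\leq\mathcal{N}_\leq\leq t(M+1).\]
\end{theorem}

All of the global information is contained in $\Theta$, about which nothing is assumed except invertibility. The proof is thus mainly a study of the single matrix $B(s)$. We cut it at degree $M$, eliminate the block of low degree, and show that after rescaling almost all of the resulting entries vanish modulo the maximal ideal. The Fredholm determinant then reduces to a power of the variable times a product of two $t\times t$ determinants.

To estimate these entries we treat them as meromorphic functions of $s$ on the closed unit disc. In \S\ref{se:generic} we bound their Gauss norms, and in \S\ref{se:poles} we find their poles. The method of locating the poles is taken from \cite{LTXZ}: the trace and the Atkin--Lehner involution force a truncated matrix to have a large kernel at classical weights, and the resulting zeros of its determinant, whose multiplicities are those of the ghost series \cite{BePo19}, exhaust its degree. The quantities $m-\lfloor m/p\rfloor$ which make up that degree occur already in \cite{LWX17}.

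The remaining obstacle is that a pole $q$ can be extremely close to $k-2$. We overcome it by computing the singular part at $q$ exactly. It is governed by a single residue, which is a ratio of factorials. In \S\ref{se:tech} we use the fact that $k$ is an integer to show that this residue contains a factor which cancels $q-(k-2)$, and we deduce Theorem \ref{th:tech}. Theorem \ref{th:main} is derived in \S\ref{se:main}, which requires nothing from \S\S\ref{se:generic}--\ref{se:tech} beyond the statement above. An example is given in \S\ref{se:example}.

\section{Estimates at the generic weight}\label{se:generic}

Throughout \S\S\ref{se:generic}--\ref{se:tech} we fix an admissible integer $M=pn$. Note that $p^{e-1}\mid n$ and $M\geq160$.

\subsection{Notation}

Let $\F$ be the fraction field of $\Q_p(\sqrt p)\langle s\rangle$, with its Gauss valuation $v_G$. We recall that if $v_G(f)=0$ then the number of zeros minus the number of poles of $f$ in the disc $|s|\leq1$ is the degree (numerator minus denominator) of its reduction in $\mathbb{F}_p(s)$. The entries of $B=B(s)$ are analytic on this disc, and we view $B$ as a map from tuples of polynomials over $\F$ to tuples of formal power series. All matrix products in this section and the next involve only finite sums.

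We divide every matrix into blocks, block $1$ consisting of the degrees $m<M$ and block $2$ of the degrees $m\geq M$. If $C_{11}$ is invertible then the \emph{pivot blocks} of a matrix $C$ are
\[X=C_{11}^{-1},\quad Y=-C_{11}^{-1}C_{12},\quad Z=C_{21}C_{11}^{-1},\quad S=C_{22}-C_{21}C_{11}^{-1}C_{12}.\]
Writing $\ba^1,\ba^2$ for the two blocks of a vector $\ba$, they are characterised by the property that $\bb=C\ba$ if and only if
\begin{equation}\label{eq:pivot}\ba^1=X\bb^1+Y\ba^2,\qquad\bb^2=Z\bb^1+S\ba^2.\end{equation}
We say that the degrees $M+i$ and $M-1-i$ have \emph{distance} $i\geq0$. The distance of a matrix entry is the sum of the distances of its row and its column. Define diagonal matrices $\Delta$ and $\Delta':=p^{-M}\Delta^{-1}D$ by
\[\Delta_{M+i}=\Delta'_{M+i}=p^{i/2},\qquad\Delta_{M-1-i}=p^{-i/2},\qquad\Delta'_{M-1-i}=p^{-1-i/2},\]
and put $\tilde B:=\gamma^{-1}\Delta'B\Delta$. From now on $X,Y,Z,S$ denote the pivot blocks of $\tilde B$. Their existence is part of the next result.

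\begin{proposition}\label{pr:generic}
The function $\det B_{11}$ has exactly $(p^2-1)Mn/2$ zeros in the disc $|s|\leq1$, counted with multiplicity. Every entry of $X$, $Z$ or $S$ of distance $d$ has Gauss valuation at least $d/4$, and every entry of $Y$ of distance $d$ has Gauss valuation at least $(d+1)/4$.
\end{proposition}

\subsection{A change of basis}

If $\Phi\in\Z_p[z]$ is monic and congruent to $z^p-z$ modulo $p$, and $m=pj+r$ with $0\leq r<p$, we write $\Phi_{(m)}:=z^r\Phi^j$. This polynomial is monic of degree $m$.
\begin{lemma}\label{le:pd}
The coefficient $c$ of $z^{m'}$ in $\Phi_{(m)}$ satisfies $v(c\cdot m'!/m!)\geq-(m-m')/(p-1)$.
\end{lemma}
\begin{proof}
Let $\varrho:=p^{1/(p-1)}$ and define a submultiplicative norm on polynomials by $\|\sum c_mz^m/m!\|:=\max|c_m|\varrho^m$. We must show that $\|\Phi_{(m)}/m!\|\leq\varrho^m$. Write $\Phi/p=z^p/p-z/p+\Xi$ where $\Xi\in\Z_p[z]$ has degree less than $p$. Each of the three summands $F$ satisfies $\|F^i/i!\|\leq\varrho^{pi}$ for all $i$. For the first this holds because $v(p^ii!)=v((pi)!)$, for the second because $p\varrho=\varrho^p$, and for the third because $\|\Xi\|\leq\varrho^{p-1}$ and $|i!|^{-1}\leq\varrho^i$. The multinomial theorem gives $\|\Phi^j/(p^jj!)\|\leq\varrho^{pj}$. Since $\|z^r\|\leq\varrho^r$ and $v(m!)=v(p^jj!)$ the lemma follows.
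\end{proof}

\subsection{Proof of Proposition \ref{pr:generic}}

Write $J_m:=\binom sm$ and $f^{[j]}:=f^{(j)}/j!$. For $g_{xy}=\sm abcd$ put
\[\xi_{xy}:=b/d,\qquad\eta_{xy}:=c/d,\qquad u_{xyj}:=\chi_s(d)(d^{-2}\det g_{xy})^j.\]
Each $u_{xyj}$ reduces to a nonzero constant. We have
\[\frac{az+b}{cz+d}=\xi_{xy}+\frac{\det g_{xy}}{d^2}\cdot\frac{z}{1+\eta_{xy}z},\qquad\binom{s-j}{m-j}=\frac{J_m}{J_j}\binom mj,\]
so by Taylor's formula the coefficient of $z^m$ in $f|g_{xy}$ is
\begin{equation}\label{eq:taylor}J_m\sum_{j\geq0}\frac{u_{xyj}}{J_j}\,(z^m)^{[j]}(\eta_{xy})\,f^{[j]}(\xi_{xy}).\end{equation}
In terms of the action on the projective line, $\xi_{xy}=g_yg_x^{-1}(\infty)$ and $\eta_{xy}=-\xi_{yx}$. The points $g_x^{-1}(\infty)$ are distinct modulo $p$, and hence the polynomials
\[\Phi^y:=\prod_{x\neq y}(z-\xi_{xy}),\qquad\Psi^x:=\prod_{y\neq x}(z-\eta_{xy})\]
are all congruent to $z^p-z$.

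Let $E$ be the upper unitriangular matrix which in component $y$ takes $z^m$ to $\Phi^y_{(m)}$. Let $L$ be the lower unitriangular matrix whose $(m,m')$ entry in component $x$ is $J_m/J_{m'}$ times the coefficient of $z^{m'}$ in $\Psi^x_{(m)}$. By \eqref{eq:taylor},
\begin{equation}\label{eq:LBE}LBE=\operatorname{diag}\left(J_m/J_{\lfloor m/p\rfloor}\right)\Omega,\end{equation}
where the entry of $\Omega$ in row $(x,m)$ and column $(y,m')$ is zero for $x=y$ and is otherwise
\[\sum_{j\geq\max\{\lfloor m/p\rfloor,\lfloor m'/p\rfloor\}}\frac{J_{\lfloor m/p\rfloor}}{J_j}\,u_{xyj}\,(\Psi^x_{(m)})^{[j]}(\eta_{xy})\,(\Phi^y_{(m')})^{[j]}(\xi_{xy}).\]
For $j>i$ we have
\[\frac{J_i}{J_j}=\frac{(i+1)(i+2)\cdots j}{(s-i)(s-i-1)\cdots(s-j+1)}.\]
It follows that all entries of $\Omega$ satisfy $v_G\geq0$ and that those of $\Omega_{12}$ satisfy $v_G\geq v(n)\geq1$. It follows also that the reduction of each entry is regular at $s=\infty$, and that only the term $j=\lfloor m/p\rfloor$ can contribute to its value there.

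The value at $\infty$ of the reduction of $\Omega$ is therefore block triangular with respect to $\lfloor m/p\rfloor$. Its $j^{\mathrm{th}}$ diagonal block has entry $u_{xyj}\eta_{xy}^r\xi_{xy}^{r'}$ modulo $p$ in row $(x,pj+r)$ and column $(y,pj+r')$ when $x\neq y$. This block factors through a space with basis the ordered pairs $x\neq y$ as a product of three square matrices: the direct sum over $x$ of the Vandermonde matrices $(\eta_{xy}^r)_{r,y}$, the diagonal matrix $(u_{xyj})$, and the direct sum over $y$ of the Vandermonde matrices $(\xi_{xy}^{r'})_{x,r'}$. All three are invertible. Thus $v_G(\det\Omega_{11})=0$ and the reduction of $\det\Omega_{11}$ has degree zero. Since $\det(LBE)_{11}=\det B_{11}$, we see from \eqref{eq:LBE} that the number of zeros of $\det B_{11}$ is
\[(p+1)\sum_{m<M}\left(m-\lfloor m/p\rfloor\right)=\frac{(p^2-1)Mn}{2}.\]

We turn to the estimates. The pivot blocks $X_\Omega,Y_\Omega,Z_\Omega,S_\Omega$ of $\Omega$ satisfy $v_G\geq0$, and $Y_\Omega$ satisfies $v_G\geq1$. Put $\tilde L:=\Delta'L(\Delta')^{-1}$ and $\tilde E:=\Delta^{-1}E\Delta$, so that
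\[\tilde L\tilde B\tilde E=\Lambda\Omega\Delta,\qquad\Lambda:=\gamma^{-1}\Delta'\operatorname{diag}\left(J_m/J_{\lfloor m/p\rfloor}\right).\]
We have $v_G(\gamma)=-n$ and $v_G(J_m/J_{\lfloor m/p\rfloor})=-\lfloor m/p\rfloor$. The entries of $\Lambda_{22}$ and of $\Lambda_{11}^{-1}$ in a row of distance $i$ consequently have Gauss valuation $i/2-\lfloor i/p\rfloor\geq i/4$, while those of $\Delta_{22}$ and $\Delta_{11}^{-1}$ have valuation $i/2$. Hence the pivot blocks of $\Lambda\Omega\Delta$, which are
\[\hat X=\Delta_{11}^{-1}X_\Omega\Lambda_{11}^{-1},\quad\hat Y=\Delta_{11}^{-1}Y_\Omega\Delta_{22},\quad\hat Z=\Lambda_{22}Z_\Omega\Lambda_{11}^{-1},\quad\hat S=\Lambda_{22}S_\Omega\Delta_{22},\]
satisfy the bounds claimed for $X,Y,Z,S$. By \eqref{eq:pivot},
\begin{align*}X&=\tilde E_{11}\hat X\tilde L_{11},&Y&=(\tilde E_{11}\hat Y+\tilde E_{12})\tilde E_{22}^{-1},\\
Z&=\tilde L_{22}^{-1}(\hat Z\tilde L_{11}-\tilde L_{21}),&S&=\tilde L_{22}^{-1}\hat S\tilde E_{22}^{-1}.\end{align*}

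The entries of $E$ lie in $\Z_p$, and $v_G(L_{m,m'})\geq-(m-m')/4$ by Lemma \ref{le:pd}. Therefore the $(m,m')$ entries of the diagonal blocks of $\tilde E$ and $\tilde L$ have Gauss valuation at least $|m-m'|/4$, and by unitriangularity the same holds for their inverses. By the triangle inequality, multiplication by these matrices preserves the claimed bounds. An entry of $\tilde L_{21}$ of distance $d$ has Gauss valuation at least $1+d/2-(d+1)/4\geq d/4$. An entry of $\tilde E_{12}$ of distance $d\geq1$ has valuation at least $d/2\geq(d+1)/4$. Finally, an entry of $\tilde E_{12}$ of distance zero is either zero or the coefficient of $z^{M-1}$ in some $(\Phi^y)^n\equiv(z^p-z)^n$, and so is divisible by $p$. This proves the proposition.

\section{Poles at the classical weights}\label{se:poles}

For $q\in Q$ define $\ell=\ell(q):=q+1-2M$, so that $\ell>0$ precisely when $q\in Q^+$. There is an integer $\ell_0$ with $1-p<\ell_0\leq0$ such that the values of $\ell$ on $Q$ are
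\begin{equation}\label{eq:ell}\ell=\ell_0+(p-1)a,\qquad 1-n\leq a\leq M.\end{equation}
Let $R=R_q$ be the matrix which in each component takes $z^m$ to $z^{q-m}$ for $m\leq q$ and to zero for $m>q$. On $\PP_q^{p+1}$ define
\begin{equation}\label{eq:trace}(\Tr\ba)_x:=\Big(\sum_{y=0}^p\ba_y|g_y\Big)\Big|g_x^{-1}.\end{equation}
This operator has rank $q+1$ and satisfies $\Tr^2=(p+1)\Tr$. The space $\PP_q^{p+1}$ is invariant under $B(q)$, and on this space we have
\begin{equation}\label{eq:hecke}B(q)=R(\Tr-1),\qquad B(q)^{-1}=(p^{-1}\Tr-1)R.\end{equation}

\subsection{The location of the poles}

\begin{lemma}\label{le:zeros}
The entries of $B_{11}^{-1}$ have at most simple poles at the points of $Q$ and no other poles in the disc $|s|\leq1$. For $q\in Q$ the kernel of $B_{11}(q)$ is contained in $\ker\Tr$ and has dimension
\[\mu(q):=(p+1)\min\{M,q+1-M\}-(q+1).\]
\end{lemma}
\begin{proof}
The elements $\ba\in\ker\Tr$ of degree less than $\min\{M,q+1-M\}$ form a space of dimension at least $\mu(q)$. For these we have $B(q)\ba=-R\ba$, which is divisible by $z^M$, so they belong to $\ker B_{11}(q)$. Thus $\det B_{11}$ vanishes at $q$ to order at least $\dim\ker B_{11}(q)\geq\mu(q)$.

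In the notation of \eqref{eq:ell} we have $\mu(q)=(p-1)(M-a)-\ell_0$ for $a\geq1$, and $\mu(q)=p(p-1)(n+a)+p\ell_0$ for $a\leq0$. Hence
\[\sum_{q\in Q}\mu(q)=\frac{(p-1)M(M-1)}2+\frac{(p-1)M(n+1)}2=\frac{(p^2-1)Mn}2.\]
By Proposition \ref{pr:generic} all of the preceding inequalities are equalities and there are no further zeros. Since the order of vanishing equals the nullity, every elementary divisor of $B_{11}$ over the local ring at $q$ is $1$ or $s-q$.
\end{proof}

\subsection{The singular parts}

We will apply the following observation twice, the second time with the roles of the two blocks interchanged.
\begin{lemma}\label{le:rank}
Let $C$ be a finite block matrix over $\F$ which is regular at $q$. Suppose that $C_{11}^{-1}$ has at most a simple pole at $q$ and that $C(q)$ and $C_{11}(q)$ have the same rank. Then $C_{11}^{-1}C_{12}$ and $C_{21}C_{11}^{-1}$ are regular at $q$, and $C_{22}-C_{21}C_{11}^{-1}C_{12}$ vanishes at $q$.
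\end{lemma}
\begin{proof}
By the equality of ranks there are constant matrices $F,G$ such that $C_{12}=C_{11}F$, $C_{21}=GC_{11}$ and $C_{22}=GC_{11}F$ at $s=q$. Write $C_{12}=C_{11}F+(s-q)F'$ and $C_{21}=GC_{11}+(s-q)G'$ with $F',G'$ regular, and substitute.
\end{proof}

Let $\rho_q$ be the residue at $q$ of $1/(p\gamma)$ if $q\in Q^+$, and of $\gamma$ if $q\in Q^-$. Define
\[A=A_q(s):=\frac{p^{|\ell|/2}\rho_q}{s-q}.\]
We need two further matrices, each acting componentwise with entries $0$ and $1$. The matrix $V$ has entry $1$ in a row of distance $i$ and a column of distance $j$ exactly when $i=j+|\ell|$, and the matrix $H$ has entry $1$ exactly when $i+j+1=|\ell|$. The blocks to which their rows and columns belong are dictated by the formulas below. For $q\in Q^+$ define
\begin{equation}\label{eq:upper}\begin{gathered}X':=X,\qquad Y':=Y-AXV^\top,\qquad Z':=Z+pAVX,\\
S':=S-AZV^\top+pAVY-pA^2VXV^\top+\sqrt p\,AH,\end{gathered}\end{equation}
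and for $q\in Q^-$ define
\begin{equation}\label{eq:lower}\begin{gathered}S':=S,\qquad Y':=Y+AVS,\qquad Z':=Z-pASV^\top,\\
X':=X-pAYV^\top+AVZ-pA^2VSV^\top+\sqrt p\,AH.\end{gathered}\end{equation}
In both cases $X,Y,Z,S$ are recovered from $X',Y',Z',S'$ by the same formulas with $-A$ in place of $A$.

\begin{proposition}\label{pr:singular}
If $q\in Q^+$ then every entry of $X',Y',Z',S'$ of distance less than $M+\ell$ is regular at $q$. If $q\in Q^-$ then all of their entries are regular at $q$.
\end{proposition}
\begin{proof}
Let $B^{[q]}$ be the submatrix of $B$ formed by the rows and columns of degree at most $q$.

Suppose that $q\in Q^+$. The function $c:=p\rho_q\gamma/(s-q)$ takes the value $1$ at $q$, and directly from the definitions
\[\gamma^{-1}\Delta'(B+cR)\Delta=\tilde B+A\begin{pmatrix}0&V^\top\\pV&\sqrt p\,H\end{pmatrix}.\]
The pivot blocks of this matrix are those given in \eqref{eq:upper}. Their entries of distance less than $M+\ell$ involve only degrees at most $q$, so they may be computed from $C:=B^{[q]}+cR$. By \eqref{eq:hecke} the matrix $C(q)=R\Tr$ has rank $q+1$, and by Lemma \ref{le:zeros} so does $C_{11}(q)=B_{11}(q)$. Apart from constant diagonal factors, the entries in question are entries of
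\[\gamma C_{11}^{-1},\qquad C_{11}^{-1}C_{12},\qquad C_{21}C_{11}^{-1},\qquad\gamma^{-1}(C_{22}-C_{21}C_{11}^{-1}C_{12}).\]
Since $\gamma$ has a simple zero at $q$, they are regular by Lemmas \ref{le:zeros} and \ref{le:rank}.

Suppose instead that $q\in Q^-$, so that $\gamma$ has a simple pole at $q$. Then $S'=S$ is regular by Lemma \ref{le:zeros}. Let $c:=\rho_q/((s-q)\gamma)$, which again takes the value $1$ at $q$, and for $\bb=B\ba$ define $\hat\ba:=\ba+cR\bb$. We have
\[c\gamma\,\Delta^{-1}R(\Delta')^{-1}=A\begin{pmatrix}\sqrt p\,H&V\\pV^\top&0\end{pmatrix}.\]
The vectors $\Delta^{-1}\ba$ and $\gamma^{-1}\Delta'\bb$ satisfy \eqref{eq:pivot}. Substituting the last identity shows that $\Delta^{-1}\hat\ba$ and $\gamma^{-1}\Delta'\bb$ satisfy \eqref{eq:pivot} with the matrices \eqref{eq:lower} in place of $X,Y,Z,S$. It therefore suffices to prove the following two statements:
\begin{enumerate}[(a)]
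\item if $\bb^1=0$ and $\hat\ba^2$ is constant then $\hat\ba^1$ is regular at $q$;
\item if $\hat\ba^2=0$ and $\bb^1$ is constant then $\bb^2$ is regular at $q$ and $\hat\ba^1$ vanishes at $q$.
\end{enumerate}

In case (a) we have $\ba^2=\hat\ba^2$, since $R_{22}=0$. By Lemma \ref{le:zeros} the vector $\ba$ has at most a simple pole, with residue $\ba^\circ\in\ker B_{11}(q)\subseteq\ker\Tr$. The residue of $\hat\ba$ is then $\ba^\circ+RB(q)\ba^\circ=\Tr\ba^\circ=0$, as required.

In case (b) the vector $\ba$ has degree at most $q$. Let $\bb_*$ be the part of $\bb$ of degree at most $q$. Then $\hat\ba=C\bb_*$, where now $C:=(B^{[q]})^{-1}+cR$. By \eqref{eq:hecke} this matrix is regular at $q$, and $C(q)=p^{-1}\Tr R$ has rank $q+1$. Since $R_{22}=0$, the inverse of $C_{22}$ is the Schur complement $B^{[q]}_{22}-B^{[q]}_{21}B_{11}^{-1}B^{[q]}_{12}$, which has at most a simple pole. Moreover $B^{[q]}(q)$ maps $\ker B_{11}(q)$ bijectively onto $\ker C_{22}(q)$, so the rank of $C_{22}(q)$ is $(p+1)(q+1-M)-\mu(q)=q+1$. Lemma \ref{le:rank} now shows that $\bb_*^2=-C_{22}^{-1}C_{21}\bb^1$ is regular and that $\hat\ba^1=(C_{11}-C_{12}C_{22}^{-1}C_{21})\bb^1$ vanishes at $q$. Finally $\ba=(B^{[q]})^{-1}\bb_*$ is regular, and hence so is the whole of $\bb=B\ba$.
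\end{proof}

\begin{corollary}\label{co:poles}
An entry of $X$, $Y$, $Z$ or $S$ of distance $d$ can have poles only at points $q\in Q$ with $|\ell(q)|\leq d+1$. Its poles in $Q^+$ and $Q^-$ have order at most $\nu^+$ and $\nu^-$ respectively, where $(\nu^+,\nu^-)$ is $(0,2)$ for $X$, $(1,1)$ for $Y$ and $Z$, and $(2,0)$ for $S$.
\end{corollary}
\begin{proof}
The orders of the poles, and the absence of poles outside $Q$, follow from Lemma \ref{le:zeros} and the definition of $\gamma$. If $|\ell(q)|>d+1$ then the terms in \eqref{eq:upper} or \eqref{eq:lower} which involve $A$ contribute nothing at distance $d$, so the entry is regular at $q$ by Proposition \ref{pr:singular}.
\end{proof}

\section{Proof of Theorem \ref{th:tech}}\label{se:tech}

We now specialise to $s=k-2$. The integrality of $k$ and the precise form of Definition \ref{de:adm} are used in the following lemma.

\begin{lemma}\label{le:residue}
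For every $q\in Q$, both $v_G(A_q)$ and $v(A_q(k-2))$ are at least $1+|\ell(q)|/4$.
\end{lemma}
\begin{proof}
Let $a$ be as in \eqref{eq:ell}, and write $\doteq$ for equality up to a $p$-adic unit. We have $M!\doteq p^nn!$ and $(M-1)!\doteq p^{n-1}(n-1)!$. If $a\geq1$ then
\[\rho_q\doteq\frac{p^{n-1}(n+a-1)!}{(a-1)!^2(M-a)!}\doteq\binom{M-1}{a-1}\frac{n(n+1)\cdots(n+a-1)}{(a-1)!},\]
and if $a=-b\leq0$ then
\[\rho_q\doteq\frac{p^{-n}(M+b)!}{b!^2(n-1-b)!}\doteq\binom{M+b}{b}\frac{n(n-1)\cdots(n-b)}{b!}.\]
In both cases $v(\rho_q)\geq v(n)\geq e-1\geq1$, which proves the bound for $v_G(A_q)$.

Put $r:=k-1-\ell$, so that $q-(k-2)=2M-r$. Since $q$ is classical, $r\equiv2M\equiv2\pmod{p-1}$. In particular $r$ is even and nonzero. If $|\ell|<L_0$ then $|r|<p^{e-1}$, so $v(2M-r)=v(r)\leq e-2$ and $v(A_q(k-2))\geq1+|\ell|/2$. The same conclusion is obvious if $p\nmid r$.

Suppose then that $|\ell|\geq L_0$ and $p\mid r$. The integer $u:=r/(2p)$ satisfies
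\[q-(k-2)=2p(n-u).\]
As $|\ell|\geq|k-1|$, we have $u\ell\leq0$ and $|u|\leq|\ell|/p$. If $a\geq1$ then $\ell\leq(p-1)a$, whence $-a<u\leq0$. If $a=-b\leq0$ then $|\ell|<(p-1)(b+1)$, whence $0\leq u\leq b$. In either case $n-u$ is one of the consecutive factors in the numerator of our last expression for $\rho_q$. The other factors form two runs of consecutive integers, of lengths $i$ and $j$ say, so their product is divisible by $i!j!$. The denominator is $(i+j)!$, where $i+j\leq|\ell|$. Since $v\big(\binom{i+j}i\big)\leq\log_p|\ell|$ we obtain $v(\rho_q)\geq v(n-u)-\log_p|\ell|$. Therefore
\[v(A_q(k-2))\geq\frac{|\ell|}2-1-\log_5|\ell|\geq1+\frac{|\ell|}4,\]
where the last step uses $|\ell|\geq16$.
\end{proof}

\begin{proposition}\label{pr:special}
At $s=k-2$ all entries of $X,Y,Z,S$ have non-negative valuation. All entries of positive distance, and all entries of $Y$, have valuation at least $1/4$.
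\end{proposition}
\begin{proof}
We use two elementary facts. First, if the poles of $f\in\F$ lie in $Q$ and have orders at most $\nu(q)$, then applying the maximum principle to $f\prod(s-q)^{\nu(q)}$ gives
\begin{equation}\label{eq:max}v(f(k-2))\geq v_G(f)-\sum_{q}\nu(q)\,v(k-2-q).\end{equation}
Secondly, suppose that $\mathcal{S}$ consists of $r+1$ consecutive elements of $Q$ and that $q\in\mathcal{S}$ maximises $v(k-2-q)$. Then $v(k-2-q')\leq v(q-q')$ for every other $q'\in\mathcal{S}$, and so
\begin{equation}\label{eq:ap}\sum_{q'\in\mathcal{S}\setminus\{q\}}v(k-2-q')\leq v(r!)\leq\max\left\{0,\frac{r-1}4\right\}.\end{equation}

Let $f$ be an entry of distance $d$ and let $\mathcal{S}:=\{q\in Q\colon|\ell(q)|\leq d+1\}$. If $\mathcal{S}$ is empty then $f$ has no poles and the result follows from Proposition \ref{pr:generic}, so we assume that it is nonempty.

Suppose first that $d\geq M$. We apply \eqref{eq:ap} separately to $\mathcal{S}\cap Q^+$ and $\mathcal{S}\cap Q^-$, for each of which $r\leq(d+1)/4$. In each case the omitted term is at most $\log_p((p+2)M)\leq\log_5(7d)$. Since $\nu^++\nu^-=2$ in Corollary \ref{co:poles} and $d\geq160$, the inequality \eqref{eq:max} yields
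\[v(f(k-2))\geq\frac d4-2\left(\frac d{16}+\log_5(7d)\right)>1.\]

Suppose now that $d<M$. Choose $q\in\mathcal{S}$ which maximises $v(k-2-q)$ and form the corresponding matrices $X',Y',Z',S'$. Let $f'$ be any of their entries of distance $d'\leq d$. By \eqref{eq:upper} or \eqref{eq:lower} it is the sum of the corresponding entry of $X,Y,Z,S$ and of terms of the following three kinds, each multiplied by a constant of non-negative valuation:
\begin{itemize}
\item $A$ times an entry of distance $d'-|\ell|$;
\item $A^2$ times an entry of distance $d'-2|\ell|$;
\item $A$ itself, if $|\ell|=d'+1$.
\end{itemize}
Proposition \ref{pr:generic} and Lemma \ref{le:residue} therefore give $v_G(f')\geq d'/4$, with an additional $1/4$ for entries of $Y'$. By Corollary \ref{co:poles} and Proposition \ref{pr:singular} the poles of $f'$ lie in $\mathcal{S}\setminus\{q\}$ and have order at most two. For the set $\mathcal{S}$ we have $r\leq(d+1)/2$, so \eqref{eq:max} and \eqref{eq:ap} give
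\[v(f'(k-2))\geq\frac{d'}4-\max\left\{0,\frac{d-1}4\right\},\]
again with an additional $1/4$ for $Y'$. We now express $f$ in terms of such entries $f'$ by inverting \eqref{eq:upper} or \eqref{eq:lower}, and use the bound on $A_q(k-2)$ from Lemma \ref{le:residue}. The outcome is
\[v(f(k-2))\geq\frac d4-\max\left\{0,\frac{d-1}4\right\}=\frac{\min\{d,1\}}4,\]
with an additional $1/4$ if $f$ is an entry of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tech}]
We evaluate every matrix at $s=k-2$ and work with null sequences over $\Q_p(\sqrt p)$. We use the same letters for $\tilde B,X,Y,Z,S$ and for their $h$-fold direct sums. Note that $B_{11}(k-2)$ is invertible by Lemma \ref{le:zeros}, and that $\tilde B$ is compact because $B$ has integral entries.

Let $\tilde\Theta:=\Delta^{-1}\Theta\Delta$. We claim that $\tilde\Theta$ is integral and that its reduction preserves degree. The valuation of $\Delta_{m+1}/\Delta_m$ is $1/2$, except for $m=M-1$ when it is zero. The claim therefore follows from \eqref{eq:theta} for all entries other than those with $(m,m')=(M-1,M)$. For $g=\sm abcd\in I$ the series $z^M|g$ is congruent modulo $p$ to a multiple of $(az+b)^M$, whose coefficient of $z^{M-1}$ is divisible by $M$. This deals with the remaining entries. The same reasoning applies to $\Theta^{-1}$, so the reduction of $\tilde\Theta$ acts in each degree $m$ by a matrix $\theta_m\in GL_t(\mathbb{F}_p)$.

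We have $\tilde\Theta\tilde B=(p^M\gamma)^{-1}\Delta^{-1}U\Delta$, and conjugation by a diagonal matrix does not affect principal minors. Hence $\mathcal{N}_<$ and $\mathcal{N}_\leq$ are the numbers of zeros of $\det(1-T\tilde\Theta\tilde B)$ in the discs $|T|<1$ and $|T|\leq1$ respectively. Since $\tilde B\sm XY01=\sm10ZS$, the multiplicativity of the Fredholm determinant \cite{Se62} gives
\[\det X\cdot\det(1-T\tilde\Theta\tilde B)=\det\left(\begin{pmatrix}X&Y\\0&1\end{pmatrix}-T\tilde\Theta\begin{pmatrix}1&0\\Z&S\end{pmatrix}\right).\]
The matrix on the right is a compact perturbation of the identity. By Proposition \ref{pr:special} it is integral and its reduction is block triangular. Furthermore the reductions of $X$ and $S$ vanish outside their $t\times t$ submatrices $X_0$ and $S_0$ of distance zero. The reduction of the right-hand side is thus a nonzero constant multiple of
\[T^{t(M-1)}\det(X_0-T\theta_{M-1})\det(1-T\theta_MS_0).\]
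The first determinant has degree exactly $t$, and the second has degree at most $t$ and constant term $1$. The order of vanishing of this polynomial at zero therefore lies between $t(M-1)$ and $tM$, and its degree lies between $tM$ and $t(M+1)$. By the Weierstrass preparation theorem these two numbers are $\mathcal{N}_<$ and $\mathcal{N}_\leq$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{se:main}

Suppose for the moment that $N\geq4$. The group $\Gamma':=\Gamma_1(N)$ is then free of rank $r=1+[SL_2(\Z):\Gamma']/12$. Let $\Gamma:=\Gamma'\cap\Gamma_0(p)$ and choose representatives $g_0=1,g_1,\ldots,g_p$ for $\Gamma\backslash\Gamma'$. These also represent $I\backslash GL_2(\Z_p)$, and we use them to define $B(s)$. We require two standard results.
\begin{enumerate}[(A)]
\item For $q>0$ the characteristic polynomial of $U_p$ on $H^1(\Gamma,\PP_q)$ is the product of its characteristic polynomials on $M_{q+2}(\Gamma)$ and $S_{q+2}(\Gamma)$. This is the Eichler--Shimura isomorphism, see \cite[Chapter 6]{Hi93}.
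\item Given $\sigma$, if $q$ is classical, sufficiently large, and sufficiently close to $k-2$ in $\Z_p$, then the slopes of weight $k$ which are at most $\sigma$ coincide, with multiplicity, with the slopes of $U_p$ on $M_{q+2}(\Gamma)$ which are at most $\sigma$. This combines the local constancy of slopes \cite{Co97,Wa98} with Coleman's classicality theorem \cite{Co96}.
\end{enumerate}

\begin{lemma}\label{le:complex}
There exist families $U^0(s)$ and $U^1(s)$ of the form \eqref{eq:U}, with $h=1$ and $h=r$ respectively, such that for every classical $q>0$
\[\det\left(1-TU_p\mid H^1(\Gamma,\PP_q)\right)=\frac{\det\big(1-TU^1(q)\mid\PP_q^{r(p+1)}\big)}{\det\big(1-TU^0(q)\mid\PP_q^{p+1}\big)}.\]
\end{lemma}
\begin{proof}
Let $F_0:=\Z[\Gamma']$ and let $F_1\subset F_0$ be the augmentation ideal, which is a free left $\Z[\Gamma']$-module of rank $r$. The complex $\Hom_\Gamma(F_0,\PP_q)\to\Hom_\Gamma(F_1,\PP_q)$ has zero kernel and has cokernel $H^1(\Gamma,\PP_q)$. If $(u_j)$ is a $\Z[\Gamma']$-basis of $F_i$ then $(g_xu_j)$ is a $\Z[\Gamma]$-basis, and we take the values $\phi(g_xu_j)$ as the coordinates of a cochain $\phi$. The chain map $(\Tr\phi)(u):=\sum_y\phi(g_yu)|g_y$ induces the composite of corestriction and restriction. In these coordinates it is a direct sum of copies of \eqref{eq:trace}.

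Choose integers $\alpha,\beta$ with $p\alpha-N\beta=1$. The matrix
\[W:=\begin{pmatrix}p&\beta\\Np&p\alpha\end{pmatrix}=\begin{pmatrix}0&1\\p&0\end{pmatrix}\iota,\qquad\iota:=\begin{pmatrix}N&\alpha\\p&\beta\end{pmatrix}\in I,\]
normalises $\Gamma$. Let $w$ be the additive bijection of $F_0$ which fixes the $\Z[\Gamma]$-basis $1,g_1-1,\ldots,g_p-1$ and satisfies $w(gu)=WgW^{-1}w(u)$ for all $g\in\Gamma$. It preserves the augmentation and hence restricts to a bijection of $F_1$. Thus $(W\phi)(u):=\phi(wu)|W$ is a chain map which induces the usual action of $W$ on cohomology.

On each $F_i$ the map $w$ takes the basis $(g_xu_j)$ to another basis, so it is described by an invertible matrix $\vartheta$ over $\Z[\Gamma]$. The matrix $\sm01p0$ acts on $\PP_q$ as $DR$. In coordinates the chain map $W$ is therefore $\Theta(q)DR$, where $\Theta:=(W^{-1}\vartheta W)\iota^{-1}$ is invertible over $\Z[I]$ and independent of $q$. By \eqref{eq:hecke} the chain map $W\circ(\Tr-1)$ is given in each cohomological degree by an operator of the form \eqref{eq:U}.

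On cohomology this chain map induces the Hecke operator of $(\Gamma'\setminus\Gamma)W$. By the Bruhat decomposition of $SL_2(\mathbb{F}_p)$ this set is a single double coset of $\Gamma$. It contains $\sm p001$, because $\sm p001W^{-1}=\sm{p\alpha}{-\beta}{-N}{1}\in\Gamma'\setminus\Gamma$. Its Hecke operator is therefore conjugate to $U_p$ by the action of $\sm0{-1}{Np}0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We begin with (iii). Fix an admissible $M$. In this paragraph we count slopes less than $\sigma(M)$; the argument for slopes at most $\sigma(M)$ is identical. The entries of $U^i(s)$ are continuous in $s\in\Z_p$ and its rows of degree $m$ are divisible by $p^m$, so the number of its slopes which we are counting is locally constant in $s$. For classical $q$ the operator $U^i(q)$ preserves the polynomials of degree at most $q$, and its slopes on the quotient are at least $q+1$. Take $q$ classical, large, and close to $k-2$. By Lemma \ref{le:complex} and Theorem \ref{th:tech} the count for $H^1(\Gamma,\PP_q)$ differs from $(r-1)(p+1)M$ by at most $(r+1)(p+1)$. By (A) it differs from twice the count for $M_{q+2}(\Gamma)$ by at most the number of cusps of $\Gamma$. Together with (B) this proves (iii).

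For (i) we may assume that $N\geq4$, since forms of level $N$ are also forms of level $4N$. Let $M_0<M_1<\cdots$ be the admissible integers. Theorem \ref{th:tech}, applied with any $\Theta$, shows that the integers $\sigma(M_j)$ are strictly increasing, because $\sigma(M_{j+1})\leq\sigma(M_j)$ would imply $tM_{j+1}\leq t(M_j+1)$. Every interval of length one is consequently covered by two of the intervals $(-\infty,\sigma(M_0)]$ and $[\sigma(M_j),\sigma(M_{j+1})]$. Since $M_0$ and $M_{j+1}-M_j$ are $O(1+|k|)$, part (iii) shows that each of these intervals contains $O(1+|k|)$ slopes. The denominator of a slope divides its multiplicity, as $D(k,T)$ has coefficients in $\Q_p$. This proves (i).

Finally, the overconvergent forms of weight $k$ and a given finite slope make up a vector space over $\Q_p$ of dimension at most $C(1+|k|)$ on which the Hecke operators act and commute. Each system of eigenvalues in this space generates an extension of $\Q_p$ of degree at most $C(1+|k|)$. There are only finitely many such extensions inside $\overline{\Q}_p$, and their compositum has the property required in (ii).
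\end{proof}

\section{An example}\label{se:example}

When $k=2$ the classical integers are the multiples of $p-1$, and the definition in \S\ref{ss:defs} becomes
\begin{equation}\label{eq:example}\sigma(M)=M-n+v\left(\frac{\big\lfloor\frac{(p+1)M}{p-1}\big\rfloor!\,\big\lfloor\frac{(p+1)n}{p-1}\big\rfloor!}{\big\lfloor\frac{2M}{p-1}\big\rfloor!^{\,2}}\right).\end{equation}
For $p=5$ the admissible integers are $625$, $3125$, $5625$, $8125,\ldots$, and the first four values of $\sigma(M)$ are $625$, $3125$, $5625$ and $8123$. These values do not depend on the level. In level $N=4$, for instance, Theorem \ref{th:main}(iii) places $3M+O(1)$ slopes below $\sigma(M)$, and hence $7500+O(1)$ slopes between any two consecutive values.

Our proof does not apply to $p=2$. We note nevertheless that substituting $p=2$ and $M=4j$ in the right-hand side of \eqref{eq:example} gives exactly $2v((3j)!/j!)$, which is one less than the $j^{\mathrm{th}}$ slope in Theorem \ref{th:bc}. In this sense Theorem \ref{th:main}(iii) is a version of the formula of Buzzard and Calegari which remains valid without any regularity hypothesis.

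\section{Uniformity in the weight}\label{se:uniform}

We have bounded the denominator of a slope by its multiplicity. Because of the forms which are new at $p$, no argument which bounds the multiplicity of every slope can give a constant independent of $k$. Wan's conjecture in its uniform form is therefore not settled by this article. Nor does Theorem \ref{th:main}(ii) address Buzzard's question \cite{Bu05} on the $p$-adic coefficient fields of classical forms of all weights simultaneously.

To obtain uniformly bounded denominators it would suffice to bound the multiplicities of those slopes which are not half-integers. Propositions \ref{pr:generic} and \ref{pr:singular} depend on $k$ only through its class modulo $p-1$, and their proofs apply whenever $p^2\mid M$. The dependence on the size of $k$ enters through Lemma \ref{le:residue}, in which $M$ is chosen so that every $A_q(k-2)$ is small. A uniform argument along these lines would need to control the Fredholm determinant when some of these quantities are large.

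\end{document}
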